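\documentclass{article}

\title{Points on a Line and Furstenberg Sets in High Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{obs}[thm]{Observation}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\ve}{\varepsilon}
\newcommand{\uhr}{{\upharpoonright}}
\newcommand{\form}[1]{\langle S\rangle_{#1}}

\begin{document}
\maketitle

\begin{abstract}
For vectors $a,b\in\R^{n-1}$ and a real number $x$, we bound the effective Hausdorff dimension of $(x,ax+b)$ from below in terms of $\dim(a)$, with a coefficient larger than one half. It follows that a subset of $\R^n$ that contains an $\alpha$-dimensional part of a line in every direction has Hausdorff dimension at least $(\frac12+\kappa(\alpha))(n-1)-3$, where $\kappa(\alpha)=c\alpha/\log^3(2/\alpha)$ and $c>0$ is absolute. For $\alpha\leq1/2$, earlier bounds had the form $n/2+O(1)$. Our gain $\kappa(\alpha)$ is within a factor $O(\log^3(2/\alpha))$ of the conjectured one.
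\end{abstract}

\section{Introduction}\label{sec:intro}

This paper carries the pointwise approach to Furstenberg sets from the plane to Euclidean spaces of high dimension.

The \emph{effective Hausdorff dimension} $\dim(z)$ of a point $z\in\R^n$ measures the rate at which approximations to $z$ accumulate algorithmic information. N.~Lutz and Stull~\cite{LutStu20} proved that, for real numbers $a$, $b$, and $x$,
\[\dim(x,ax+b)\geq\dim^{a,b}(x)+\min\{\dim(a,b),\dim^{a,b}(x)\}\,.\]
From this they deduced that no planar line has all its points of one dimension, and they improved the known bounds for generalized Furstenberg sets. They also proposed extending their bound to higher dimensions. The planar theory is now well understood. Stull~\cite{Stul22} showed that the dimensions of the points on any planar line cover a unit interval, and Orponen and Shmerkin~\cite{OrpShm23} and Ren and Wang~\cite{RenWan23} proved the planar Furstenberg set conjecture.

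Much less is known in $\R^n$. Call $E\subseteq\R^n$ an \emph{$\alpha$-Furstenberg set} if in every direction there is a line $\ell$ with $\dim_H(E\cap\ell)\geq\alpha$. The conjecture here, whose discrete analogue was proved by Zhang~\cite{Zhan17}, is that
\[\dim_H(E)\geq\frac{n-1}{2}+\frac{n+1}{2}\,\alpha\,.\]
The fact that two points determine a line gives the bound $(n-1)/2+\alpha$; see H\'era~\cite{Hera19}. The Kakeya maximal conjecture, a consequence of OpenAI's recently announced proof of the local smoothing conjecture (see~\cite{Wang26}), gives the bound $\alpha n$. There are also new estimates for families of lines and planes that satisfy non-concentration hypotheses~\cite{CsoStu26,OrpShm26,CSWZ26}. For general $\alpha$-Furstenberg sets with $\alpha\leq1/2$, however, we know of no bound better than $n/2+O(1)$.

There are two obstacles at $n/2$. First, the arithmetic methods of Bourgain~\cite{Bour99} and Katz and Tao~\cite{KatTao99}, which pass this threshold for Kakeya sets, need a prescribed pattern of points on each line, such as an arithmetic progression. A set of small dimension need not contain one. Second, the threshold is real over the complex numbers. The projective map $(x,z)\mapsto(1,z)/(i-x)$ sends the line $z=ax+b$ to a line of slope $b+ia$. So the image of $\R^n$, which has half the dimension of $\mathbb{C}^n$, contains a half-dimensional part of a complex line of every slope. No argument that works equally well over $\mathbb{C}$ can help when $\alpha\leq1/2$.

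Our main theorem passes the threshold for every $\alpha>0$. It makes no assumption on the line.

\begin{thm}\label{thm:main}
There is an absolute constant $c>0$ for which the following holds with
\[\kappa(\alpha)=\frac{c\,\alpha}{\log^3(2/\alpha)}\,.\]
For all $d\geq1$, $a,b\in\R^d$, and $x\in\R$ with $\alpha=\dim^{a,b}(x)>0$,
\[\dim(x,ax+b)\geq\Big(\frac12+\kappa(\alpha)\Big)\dim(a)-3\,.\]
\end{thm}

By the point-to-set principle of J.~Lutz and N.~Lutz~\cite{LutLut18}, this has a classical counterpart. Theorem~\ref{thm:furstenberg} states that a set containing $\alpha$-dimensional subsets of lines in a $\beta$-dimensional set of directions has Hausdorff dimension at least $(\frac12+\kappa(\alpha))\beta-3$, whatever the ambient dimension. In particular, every $\alpha$-Furstenberg set in $\R^n$ satisfies
\[\dim_H(E)\geq\Big(\frac12+\kappa(\alpha)\Big)(n-1)-3\,.\]
A simple example shows that $\kappa(\alpha)$ cannot be replaced by anything larger than $\alpha$. We do not reach the conjectured value $\alpha/2$, and our constant $c$ is small, so the bound improves on earlier ones only when $n$ is large. For the corresponding exceptional set problem we remove the additive constant and obtain a gain in every dimension (Theorem~\ref{thm:exceptional}). None of our proofs uses a Kakeya estimate or the planar Furstenberg theorem.

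The outline of the argument has several sources. Passing from slices to sumsets by the Balog--Szemer\'edi--Gowers theorem is due to Bourgain~\cite{Bour99}. Studying the scalars $z$ for which $A+zA$ is small, and finishing with a ratio of differences, are standard in sum-product theory~\cite{BKT04,Bour10}. The principle that the loss is governed by the arithmetic complexity of a scalar appears in work of Bukh~\cite{Bukh08} and Tao~\cite{Tao25}. Our main new ingredient is Lemma~\ref{lem:formula}, which approximates an arbitrary real number by a ratio of formulas of size only $O(\alpha^{-1}\log^3(2/\alpha))$ in the elements of an $\alpha$-dimensional set. We also arrange that the many slices these formulas use cost only an absolute additive constant.

Section~\ref{sec:prelim} collects definitions and the results that we quote. Theorem~\ref{thm:main} is proved in Section~\ref{sec:main} and applied in Section~\ref{sec:app}. Three lemmas with standard proofs are deferred to a technical appendix.

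\section{Preliminaries}\label{sec:prelim}

\subsection{Kolmogorov Complexity and Effective Dimension}

Logarithms are in base 2. We write $K$ for prefix-free Kolmogorov complexity. For $z\in\R^d$, let $z\uhr r\in2^{-r}\Z^d$ be obtained by rounding each coordinate down, and let $K_r(z)=K(z\uhr r)$. This agrees up to $O(\log r)$ with the usual definition by rational approximations~\cite{LutStu20}. The \emph{effective Hausdorff dimension} of $z$ is
\[\dim(z)=\liminf_{r\to\infty}\frac{K_r(z)}{r}\,.\]
A superscript denotes relativization to an oracle $B\subseteq\N$, or to the binary expansions of some points, as in $\dim^{B,a,b}(x)$.

\subsection{Covering Numbers}

Throughout, $r$ is a large integer and $\delta=2^{-r}$. We write $X\lesssim Y$ if $X\leq r^CY$ for some $C$ that does not depend on $r$, and $X\approx Y$ if $X\lesssim Y\lesssim X$. The constant $C$, and the constant in $O(\log r)$, may depend on the fixed data, including the ambient dimension and the constants in the hypotheses. Statements involving $r$ are asserted for sufficiently large $r$. Constants in $O(\cdot)$ terms that do not involve $r$ or $\delta$ are absolute.

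The cardinality of $X$ is $\#X$. For bounded $X\subseteq\R^d$, let $\cN_\rho(X)$ be the least number of closed balls of radius $\rho$ that cover $X$, and let $\cN=\cN_\delta$. Up to $\approx$, the number $\cN(X)$ is unchanged if we dilate $X$ by a factor $\approx1$ or move each of its points by $\lesssim\delta$. For a scalar $z$, the set $zX$ is the dilate of $X$.

An \emph{$(r,s)$-set} is a set $W\subseteq\delta\Z^d$ such that $\#W\gtrsim2^{sr}$ and, for each integer $0\leq t\leq r$, every dyadic cube of side $2^{-t}$ contains at most $\lceil2^{s(r-t)}\rceil$ points of $W$. The following discrete form of Frostman's lemma is proved in Section~\ref{ssec:spread}.

\begin{lem}\label{lem:spread}
Let $s>0$ be rational, and let the sets $W_r\subseteq2^{-r}\Z^d$ lie in a fixed bounded set. Then $W_r$ contains an $(r,s)$-set in each of the following cases.
\begin{itemize}
\item[\textup{(i)}] The sets $W_r$ are uniformly computably enumerable relative to $B$, and $z\uhr r\in W_r$, where $z$ is a fixed point with $\dim^B(z)>s$.
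\item[\textup{(ii)}] There is a measure $\mu$ such that $\mu\{z:z\uhr r\in W_r\}\gtrsim1$, and $\mu(Q)\lesssim2^{-st}$ for every dyadic cube $Q$ of side $2^{-t}$ with $0\leq t\leq r$.
\end{itemize}
\end{lem}

\subsection{Combinatorial Tools}

Ruzsa's triangle inequality~\cite{TaoVu06}, applied after rounding to $\delta\Z^d$, gives
\begin{equation}\label{eq:ruzsa}
\cN(X-Z)\,\cN(Y)\lesssim\cN(X-Y)\,\cN(Y-Z)\,.
\end{equation}
We use the Balog--Szemer\'edi--Gowers theorem in the form below, which is derived from the usual form in Section~\ref{ssec:bsg}.

\begin{lem}\label{lem:bsg}
Let $G$ be a finite set of pairs $(p,q)$ from an abelian group, and let $H\geq2$. Suppose that each of $p$, $q$, and $p+q$ takes at most $V$ values on $G$, and that $\#G\geq V^2/H$. Then there are elements $p_0,q_0$ and a set $A=-A$ of differences of first coordinates, with $0\in A$, such that
\[\#A\geq H^{-O(1)}V\,,\qquad\#(A+A+A)\leq H^{O(1)}V\,,\]
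and at least $H^{-O(1)}V^2$ pairs of $G$ lie in $(p_0+A)\times(q_0+A)$.
\end{lem}

We also quote two classical theorems.

\begin{thm}\label{thm:mann}
\textup{(Mann~\cite{Mann42})}
Suppose that $0\in\Sigma\subseteq\N$ and $\#(\Sigma\cap[1,t])\geq\sigma t$ for all integers $t\geq1$. Then for all integers $k,t\geq1$, at least $\min\{1,k\sigma\}\,t$ integers in $[1,t]$ are sums of $k$ elements of $\Sigma$.
\end{thm}

\begin{thm}\label{thm:blmn}
\textup{(Bartal, Linial, Mendel, and Naor~\cite{BLMN05})}
There is an absolute constant $\Delta\geq1$ such that every metric space $(X,d)$ with $N$ points has a subset of at least $\sqrt N$ points that carries an ultrametric $\varrho$ with $d\leq\varrho\leq\Delta d$.
\end{thm}

\section{Bounding the Dimension of $(x,ax+b)$}\label{sec:main}

We prove Theorem~\ref{thm:main} in the following relativized form.

\medskip
\noindent\textbf{Theorem~\ref{thm:main}.} (Restated) \emph{For all $a,b\in\R^d$, $x\in\R$, and $B\subseteq\N$ with $\dim^{B,a,b}(x)\geq\alpha>0$,
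\[\dim^B(x,ax+b)\geq\Big(\frac12+\kappa(\alpha)\Big)\dim^B(a)-3\,.\]}

The idea is as follows. Suppose that many lines pass through a set whose size is close to the square root of the number of lines. Then the lines fill out much of a product $A\times A$, and each slice $x=\text{const}$ resembles a set $A+\xi A$. These sets are small for an $\alpha$-dimensional set $S$ of scalars $\xi$. The set of slopes resembles $A+yA$ for one further scalar $y$, and it is large.

In Section~\ref{ssec:formula} we express $y$ by short formulas in the elements of $S$. In Section~\ref{ssec:dilates} we show that each operation in a formula enlarges the corresponding sumset by a controlled factor. Section~\ref{ssec:lines} combines these facts into a bound for finite families of lines, and Section~\ref{ssec:main} applies that bound to a single point.

\subsection{Short Formulas for Arbitrary Reals}\label{ssec:formula}

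Fix $\alpha\in(0,1]$ and put $m=\lfloor\log(2/\alpha)\rfloor$, so that $m\geq1$ and $1/\alpha<2^m\leq2/\alpha$. In this subsection $S\subseteq\R$ is a finite set satisfying
\begin{equation}\label{eq:S}
\max_{\xi\in S}|\xi|\lesssim1\qquad\text{and}\qquad\cN_{2^{-t}}(S)\gtrsim2^{\alpha t}\quad\text{for all }0\leq t\leq r\,.
\end{equation}
Let $\form{k}$ be the set of values of formulas that use the operations $+,-,\times$ and have at most $k$ leaves, each taken from $S\cup\{2,1/2\}$. Repeated leaves are counted with multiplicity.

We will use $S$ in two ways, as a source of digits and as a source of multipliers that shift those digits. The digits come from the next lemma, a Sauer--Shelah argument for trees that is given in Section~\ref{ssec:tree}.

\begin{lem}\label{lem:tree}
There is an absolute constant $c_1\in(0,1/4]$ such that, for every integer $t\in[\sqrt r,r]$, there are a set $T$ of $\lceil c_1\alpha t/m\rceil$ integers in $[0,2t]$ and a map $\phi:\{0,1\}^T\to S$ with
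\[2^{-j-1}<|\phi(\omega)-\phi(\omega')|\leq\Delta2^{-j}\]
whenever $j$ is the least position at which $\omega$ and $\omega'$ differ.
\end{lem}

For the multipliers, call an integer $l$ \emph{$k$-available} if $\form{k}$ meets $(2^{-l-1},2^{-l}]$.

\begin{lem}\label{lem:shifts}
There is an integer $0\leq t_0\leq O(\log r)$ such that, for all integers $k\geq1$ and $1\leq t\leq r-t_0$, at least $\min\{1,k\alpha/2\}\,t$ of the integers $kt_0+1,\ldots,kt_0+t$ are $4k$-available.
\end{lem}

\begin{proof}
Let $\Sigma$ be the set of $l\geq0$ such that $S-S$ meets $(2^{-l-1},2^{-l}]$. Let $\Pi(l)$ be the largest size of a subset of $S$ whose gaps all exceed $2^{-l}$. Keeping every other point shows that $\Pi(l+1)\leq2\Pi(l)$, and $\Pi(l+1)=\Pi(l)$ if $l\notin\Sigma$. Since $\Pi(0)\lesssim1$ and $\Pi(t)\geq\cN_{2^{-t}}(S)$, we get
\[\#(\Sigma\cap[0,t))\geq\alpha t-O(\log r)\qquad(0\leq t\leq r)\,.\]
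Let $t_0$ minimize $\#(\Sigma\cap[0,t))-\alpha t/2$ over integers $t\in[0,r]$. The minimum is at most $0$, so $t_0=O(\log r)$. By minimality,
\[\#(\Sigma\cap[t_0,t_0+t))\geq\alpha t/2\qquad(1\leq t\leq r-t_0)\,,\]
and in particular $t_0\in\Sigma$.

Let $\Sigma'$ consist of $0$, the numbers $l-t_0+1$ with $t_0\leq l\in\Sigma$, and all integers above $r-t_0$. Then $\Sigma'$ satisfies the hypothesis of Theorem~\ref{thm:mann} with $\sigma=\alpha/2$. If $l\in\Sigma'$ and $l\leq r-t_0$, then $t_0+l$ is $3$-available, as witnessed by a difference or half a difference.

Now let $l\leq r-t_0$ be a sum of $k$ elements of $\Sigma'$. The product of the $k$ witnesses lies in $(2^{-kt_0-l-k},2^{-kt_0-l}]$. Doubling it fewer than $k$ times shows that $kt_0+l$ is $4k$-available. Theorem~\ref{thm:mann} supplies the required number of such $l$.
\end{proof}

\begin{lem}\label{lem:formula}
There is an integer $k=O(m^3/\alpha)$, depending only on $\alpha$, such that for every $y\in\R$ with $|y|\lesssim1$ there are $u,w\in\form{k}$ with
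\[|w|\gtrsim\delta^{1/5}\qquad\text{and}\qquad|u-yw|\leq\delta\,.\]
\end{lem}

\begin{proof}
Let $t=\lfloor r/(100(m+2))\rfloor$, and take $T$ and $\phi$ from Lemma~\ref{lem:tree}. Note that $\#T\leq\alpha t/(2m)$.

\emph{Step 1: covering most scales by translates of $T$.}
We construct sets $U_0=T$ and $U_{i+1}=U_i\cup(U_i+l_i)$ for $0\leq i<m$. Thus $\#U_i\leq2^i\#T$. By Lemma~\ref{lem:shifts}, at least $2^i\alpha t/2$ integers in $[0,2^it_0+t]$ are $2^{i+2}$-available. Since $\sum_{l\in\Z}\#(U_i\cap(U_i+l))=(\#U_i)^2$, one of them, which we take as $l_i$, satisfies
\[\#(U_i\cap(U_i+l_i))\leq\frac{(\#U_i)^2}{2^i\alpha t/2}\leq\frac{\#U_i}{m}\,.\]
Hence, for an absolute constant $c_2>0$,
\[\#U_m\geq(2-1/m)^m\,\#T\geq2^{m-1}\#T\geq c_2r/m^2\,.\]
Also $U_m\subseteq[0,(m+2)t+2^mt_0]\subseteq[0,r/50]$.

By Lemma~\ref{lem:shifts} with $k=2^{m+1}$, every integer in $[r/100,r]$ is $2^{m+3}$-available. If $l'$ is a uniformly random integer in that interval, then each integer in $[3r/100,r]$ lies in $U_m+l'$ with probability at least $c_2/m^2$. Take $n_0=\lceil5m^2/c_2\rceil$ independent samples. Each such integer is then missed with probability at most $e^{-5}<1/100$. So we can fix $l'_1,\ldots,l'_{n_0}$ such that
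\[U=[0,r]\cap\bigcup_{q\leq n_0}(U_m+l'_q)\]
has at least $0.95r$ elements.

Let $\mathcal I$ be the set of pairs $\iota=(q,I)$ with $1\leq q\leq n_0$ and $I\subseteq\{0,\ldots,m-1\}$. Put $L_\iota=l'_q+\sum_{i\in I}l_i$. Then $U\subseteq\bigcup_\iota(T+L_\iota)$.

\emph{Step 2: a formula that realizes these translates.}
Let $w_i$ and $v_q$ witness the availability of $l_i$ and $l'_q$. For each $\iota=(q,I)$, choose an integer $0\leq e_\iota\leq m$ such that
\[\theta_\iota=2^{e_\iota}v_q\prod_{i\in I}w_i\in(2^{-L_\iota-1},2^{-L_\iota}]\,.\]
We claim that every sum $\sum_\iota\theta_\iota\xi_\iota$ with all $\xi_\iota\in S$ lies in $\form{O(m^3/\alpha)}$.

Each number $2^{e_\iota}\xi_\iota$ has a formula with at most $s_0=m+1$ leaves. A sum over the subsets of $\{0,\ldots,i\}$ has the form $F+w_iF'$, where $F$ and $F'$ are sums of the same kind over the subsets of $\{0,\ldots,i-1\}$. The numbers of leaves therefore satisfy $s_{i+1}\leq2s_i+2^{i+2}$, which gives $s_i\leq2^i(m+1+2i)$. The whole sum needs at most $n_0(2^{m+3}+s_m)=O(m^3/\alpha)$ leaves, as claimed.

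\emph{Step 3: producing many values.}
Let $g=\lceil20\log(32\Delta)\rceil$ and $M=\lfloor2^g/(32\Delta)\rfloor$. These are absolute constants, and $\log(M+1)\geq0.95g$. Let $U'$ be a largest subset of $U$ that lies in one residue class modulo $g$, so $\#U'\geq0.95r/g$. For each $j\in U'$, fix $\iota(j)$ with $j-L_{\iota(j)}\in T$.

Given $\nu\in\{0,\ldots,M\}^{U'}$, we define a number
\[z(\nu)=\sum_{i=1}^M\sum_{\iota\in\mathcal I}\theta_\iota\,\phi(\omega^{\iota,i})\]
by choosing the strings $\omega^{\iota,i}\in\{0,1\}^T$ as follows. Start with all strings equal to zero, and process the elements $j\in U'$ in increasing order. At stage $j$, let $\iota=\iota(j)$. For each $i\leq M$, the bit of $\omega^{\iota,i}$ in position $j-L_\iota$ has two possible settings. They give values of the term $\theta_\iota\phi(\omega^{\iota,i})$ that differ by an amount in $(2^{-j-2},\Delta2^{-j}]$. Choose the setting with the larger value if $i\leq\nu_j$, and the other setting if $i>\nu_j$.

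Suppose that $\nu$ and $\nu'$ first differ at $j$. The two processes agree before stage $j$, and just after it their sums differ by more than $2^{-j-2}$. All later stages together change each sum by at most $2M\Delta2^{-j-g}\leq2^{-j-4}$. Therefore $|z(\nu)-z(\nu')|\geq2^{-j-3}\geq\delta/8$. We have found a $\delta/8$-separated set $Z\subseteq\form{O(m^3/\alpha)}$ with
\[\#Z=(M+1)^{\#U'}\geq2^{0.9r}\,.\]

\emph{Step 4: reaching $y$.}
The elements of $Z$ have absolute value $\lesssim1$. So the numbers $z+yz'$ with $z,z'\in Z$ lie in $\lesssim2^r$ intervals of length $\delta$, and one of these intervals receives $\gtrsim2^{0.8r}$ pairs $(z,z')$. Each $z'$ occurs in at most nine of those pairs. Hence two of them, $(z_1,z_1')$ and $(z_2,z_2')$, have $|z_1'-z_2'|\gtrsim2^{-0.2r}$. Take $w=z_1'-z_2'$ and $u=z_2-z_1$.
\end{proof}

Step 3 uses the order of $\R$, through the fact that the $M$ chosen increments have the same sign. This is the step that fails over $\mathbb{C}$.

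\subsection{Sums of Dilates}\label{ssec:dilates}

For a nonempty bounded set $A=-A\subseteq\R^d$ and $z\in\R$, let
\[h(z)=\frac{\cN(A+zA)}{\cN(A)}\,.\]
The next lemma says that $\log h(z)$ grows at most linearly with the size of a formula for $z$, at a rate that does not depend on $d$.

\begin{lem}\label{lem:dilates}
Let $H\geq1$. Suppose that $\cN(A+A+A)\lesssim H\,\cN(A)$, and that $|\xi|\lesssim1$ and $h(\xi)\lesssim H$ for all $\xi\in S$. Then, for each fixed $k$, every $z\in\form{k}$ has $h(z)\lesssim H^{2k-1}$.
\end{lem}

\begin{proof}
The dilate of $A$ by $2$ lies in $A+A$, so $h(1/2)\approx h(2)\lesssim H$. Also $h(-z)=h(z)$. By induction on formulas, it suffices to show that $h(w+z)$ and $h(wz)$ are both $\lesssim H\,h(w)h(z)$ when $|w|\lesssim1$.

All dilates of $A$ are symmetric, so signs may be ignored in~(\ref{eq:ruzsa}). Let $X=A+zA$. Applying~(\ref{eq:ruzsa}) to $A+A$, $A$, and $zA$ gives
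\begin{equation}\label{eq:AX}
\cN(A+X)\lesssim H\,h(z)\,\cN(A)\,.
\end{equation}
For sums, we have $A+(w+z)A\subseteq wA+X$, and so
\[\cN(A+(w+z)A)\lesssim\frac{\cN(wA+A)\,\cN(A+X)}{\cN(A)}\lesssim H\,h(w)h(z)\,\cN(A)\,.\]

For products we may assume that $w\neq0$. Applying~(\ref{eq:ruzsa}) to $A$, $wA$, and $wzA$ gives
\[h(wz)\lesssim h(w)\,\frac{\cN(wX)}{\cN(wA)}\,.\]
By~(\ref{eq:AX}), it remains to show that
\[\frac{\cN(wX)}{\cN(wA)}\lesssim\frac{\cN(A+X)}{\cN(A)}\,.\]
If $1\leq|w|\lesssim1$, this is clear. Otherwise put $\rho=\delta/|w|>\delta$, so that the left side is $\cN_\rho(X)/\cN_\rho(A)$. Some ball $Q$ of radius $\rho$ has $\cN(A\cap Q)\geq\cN(A)/\cN_\rho(A)$. The set $X$ contains $\gtrsim\cN_\rho(X)$ points that are $5\rho$-separated. The translates of $A\cap Q$ by these points lie in $A+X$, and no ball of radius $\delta$ meets two of them. Hence $\cN(A+X)\gtrsim\cN_\rho(X)\,\cN(A)/\cN_\rho(A)$.
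\end{proof}

\subsection{Finite Families of Lines}\label{ssec:lines}

We now prove the discretized form of the main theorem. This lemma determines the constant $c$ in the definition of $\kappa$.

\begin{lem}\label{lem:lines}
Let $\alpha\in(0,1]$ and $\beta,D,R>0$. Suppose that, for infinitely many $r$ and with implied constants independent of $r$, there are
\begin{itemize}
\item an $(r,\beta)$-set $\cA\subseteq[-R,R]^d$, and
\item for each $a\in\cA$, a line $\ell_a(x)=ax+b_a$ with $b_a\in[-R,R]^d$ and an $(r,\alpha)$-set $Y_a\subseteq[-R,R]$,
\end{itemize}
such that $\cN\{(x,\ell_a(x)):a\in\cA,\ x\in Y_a\}\lesssim2^{Dr}$. Then
\[D\geq\Big(\frac12+\kappa(\alpha)\Big)\beta-3\,.\]
\end{lem}

\begin{proof}
The hypothesis implies that, for each $x$,
\begin{equation}\label{eq:slice}
\cN\{\ell_a(x):a\in\cA,\ x\in Y_a\}\lesssim2^{Dr}\,.
\end{equation}

\emph{Step 1: coordinates from three slices.}
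By the definition of an $(r,\alpha)$-set, there is $\tau\gtrsim1$ such that no interval of length $2\tau$ contains more than a third of any $Y_a$. So each $Y_a$ has three points at mutual distance at least $\tau$. There are $\lesssim\delta^{-3}$ possible triples. Hence one such triple $x_0,x_1,x_2$ lies in $Y_a$ for all $a$ in a set $\cA_1\subseteq\cA$ with $\#\cA_1\gtrsim\delta^{3-\beta}$.

For $a\in\cA_1$, put
\[p_a=\big((x_1-x_2)\ell_a(x_0)\big)\uhr r\,,\qquad q_a=\big((x_2-x_0)\ell_a(x_1)\big)\uhr r\,.\]
Also define
\[\xi(x)=\frac{(x-x_0)(x_1-x_2)}{(x_1-x)(x_2-x_0)}\,,\qquad y=-\frac{x_1-x_2}{x_2-x_0}\,.\]
We have $(x_1-x_0)\ell_a(x)=(x_1-x)\ell_a(x_0)+(x-x_0)\ell_a(x_1)$. It follows that, for $x\in[-R,R]$ with $|x-x_1|\geq\tau$ and up to errors of size $\lesssim\delta$,
\begin{align}
p_a+\xi(x)q_a&=\frac{(x_1-x_0)(x_1-x_2)}{x_1-x}\,\ell_a(x)\,,\label{eq:xi}\\
p_a+yq_a&=-(x_1-x_0)(x_1-x_2)\,a\,.\label{eq:y}
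\end{align}
Both scalar factors on the right have absolute value $\approx1$.

By~(\ref{eq:y}), each pair $(p,q)$ arises from $\lesssim1$ slopes. So the set $G=\{(p_a,q_a):a\in\cA_1\}$ has $\gtrsim\delta^{3-\beta}$ elements. By~(\ref{eq:slice}), (\ref{eq:xi}), and the identity $\xi(x_2)=1$, each of $p$, $q$, and $p+q$ takes at most $V$ values on $G$, for some $V\approx2^{Dr}$. Let
\[H=\delta^{-(2D+4-\beta)}\,.\]
Then $\#G\geq V^2/H$. Since $\#G\leq V^2$, we also have $H\gtrsim\delta^{-1}$.

Apply Lemma~\ref{lem:bsg} in the group $\delta\Z^d$ to obtain $A$, $p_0$, and $q_0$. Let $\cA_2$ be the set of $a\in\cA_1$ with $p_a\in p_0+A$ and $q_a\in q_0+A$. Then
\begin{equation}\label{eq:A2}
\#\cA_2\geq H^{-O(1)}V^2\,.
\end{equation}

\emph{Step 2: many small sums of dilates.}
Call $x\in\delta\Z\cap[-R,R]$ \emph{popular} if $x\in Y_a$ for at least $\delta^2\#\cA_2$ slopes $a\in\cA_2$. There are $\lesssim\delta^{-1}$ unpopular points, and together they lie in $Y_a$ for fewer than $\#\cA_2$ of these slopes. So for some $a^*\in\cA_2$ every point of $Y_{a^*}$ is popular. Put
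\[S=\{\xi(x):x\in Y_{a^*},\ |x-x_1|\geq\tau\}\,.\]
The points $x$ used here still form an $(r,\alpha)$-set. On them we have $|\xi(x)|\lesssim1$ and $|\xi(x)-\xi(x')|\approx|x-x'|$. Thus $S$ satisfies~(\ref{eq:S}).

Fix $\xi=\xi(x)\in S$, and let
\[G_x=\{(p_a-p_0,q_a-q_0):a\in\cA_2,\ x\in Y_a\}\subseteq A\times A\,.\]
Popularity and~(\ref{eq:A2}) give $\#G_x\gtrsim H^{-O(1)}V^2$. By~(\ref{eq:slice}) and~(\ref{eq:xi}), the values $p+\xi q$ with $(p,q)\in G_x$ meet $\lesssim V$ dyadic cubes of side $\delta$.

For each such cube that meets $A+\xi A$, choose one pair $(p',q')\in A\times A$ with $p'+\xi q'$ in the cube. To a chosen pair $(p',q')$ and a pair $(p,q)\in G_x$, associate the record
\[\big(p'-p,\ q'-q,\ (p+\xi q)\uhr r\big)\,.\]
Since $p'+\xi q'=(p'-p)+\xi(q'-q)+(p+\xi q)$, the record leaves $\lesssim1$ possibilities for $(p',q')$, and each of these determines $(p,q)$. Therefore
\[\cN(A+\xi A)\,\#G_x\lesssim\big(\#(A-A)\big)^2\,V\,.\]
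As $A-A\subseteq A+A+A$, this gives $h(\xi)\lesssim H^{O(1)}$. The hypotheses of Lemma~\ref{lem:dilates} thus hold with $H^{O(1)}$ in place of $H$.

\emph{Step 3: covering the slopes.}
Take $k$, $u$, and $w$ from Lemma~\ref{lem:formula}, applied to $S$ and $y$. The set $A$ is bounded independently of $r$, and $|u-yw|\leq\delta$. Using~(\ref{eq:ruzsa}) and Lemma~\ref{lem:dilates},
\[\cN_{\delta/|w|}(A+yA)=\cN(wA+wyA)\lesssim\cN(wA+uA)\lesssim h(w)h(u)\,\cN(A)\lesssim H^{O(k)}V\,.\]
Now $\delta/|w|\lesssim\delta^{4/5}$. By~(\ref{eq:y}), the set $\cA_2$ is covered by $\lesssim H^{O(k)}V$ dyadic cubes of side $2^{-\lceil4r/5\rceil}$. Each of them contains $\lesssim2^{\beta r/5}$ points of $\cA$. Comparing with~(\ref{eq:A2}) yields
\[V\lesssim2^{\beta r/5}H^{O(k)}\,.\]

Take logarithms, divide by $r$, and let $r\to\infty$. For $\lambda=1/(Ck)$, where $C\geq2$ is a suitable absolute constant, we obtain $\lambda(D-\beta/5)\leq2D+4-\beta$. Hence
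\[D\geq\frac{(1-\lambda/5)\beta-4}{2-\lambda}\geq\Big(\frac12+\frac{3\lambda}{20}\Big)\beta-3\,.\]
Since $k=O(\alpha^{-1}\log^3(2/\alpha))$, we have $3\lambda/20\geq\kappa(\alpha)$ if $c$ is a small enough absolute constant.
\end{proof}

\subsection{Proof of Main Theorem}\label{ssec:main}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $\dim^B(a)>0$. Since $\kappa$ is continuous and increasing, it suffices to prove that $D\geq(\frac12+\kappa(\alpha))\beta-3$ for all positive rationals
\[\alpha<\dim^{B,a,b}(x)\,,\qquad\beta<\dim^B(a)\,,\qquad D>\dim^B(x,ax+b)\,.\]
Fix an integer $R>\|a\|+\|b\|+|x|$. Let $E_r$ be the set of points $z\in2^{-r}\Z^{d+1}$ with $K^B(z)\leq Dr$. Then $\#E_r\leq2^{Dr}$, and $(x,ax+b)\uhr r\in E_r$ for infinitely many $r$. Call these precisions \emph{good}.

For $a',b'\in\delta\Z^d\cap[-R,R]^d$, let $Y_r(a',b')$ be the set of $x'\in\delta\Z\cap[-R,R]$ such that $(x',a'x'+b')$ lies within distance $C_1\delta$ of $E_r$. If the integer $C_1$ is large enough in terms of $d$ and $R$, then $x\uhr r\in Y_r(a\uhr r,b\uhr r)$ for every good $r$. The sets $Y_r(a\uhr r,b\uhr r)$ are uniformly computably enumerable relative to $(B,a,b)$. By Lemma~\ref{lem:spread}(i), there is an integer $C_2$ such that, for all large good $r$, the set $Y_r(a\uhr r,b\uhr r)$ contains an $(r,\alpha)$-set with at least $2^{\alpha r}/r^{C_2}$ points.

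Let $W_r$ be the set of all $a'$ such that, for some $b'$, the set $Y_r(a',b')$ contains an $(r,\alpha)$-set with at least $2^{\alpha r}/r^{C_2}$ points. The sets $W_r$ are uniformly computably enumerable relative to $B$, and $a\uhr r\in W_r$ for all large good $r$. By Lemma~\ref{lem:spread}(i) again, $W_r$ contains an $(r,\beta)$-set $\cA$ for all such $r$.

For each slope in $\cA$, choose an intercept and an $(r,\alpha)$-set as in the definition of $W_r$. All the resulting points lie within distance $C_1\delta$ of $E_r$, so Lemma~\ref{lem:lines} applies and gives the desired inequality.
\end{proof}

\section{Applications to Classical Fractal Geometry}\label{sec:app}

\subsection{Hausdorff Dimension}

We pass from points to sets by the following principle. For the other standard facts about Hausdorff dimension used below, see~\cite{Matt95}.

\begin{thm}\label{thm:pts}
\textup{(J.~Lutz and N.~Lutz~\cite{LutLut18})}
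Every set $E\subseteq\R^n$ satisfies
\[\dim_H(E)=\min_{B\subseteq\N}\ \sup_{z\in E}\dim^B(z)\,.\]
\end{thm}

\subsection{Generalized Sets of Furstenberg Type}

Extending the planar definition of Molter and Rela~\cite{MolRel12}, we say that $E\subseteq\R^n$ belongs to $F^n_{\alpha\beta}$ if there is a set $J\subseteq S^{n-1}$ with $\dim_H(J)\geq\beta$ such that, for each $e\in J$, some line $\ell_e$ in direction $e$ has $\dim_H(E\cap\ell_e)\geq\alpha$. No measurability is assumed. Every $\alpha$-Furstenberg set belongs to $F^n_{\alpha,n-1}$.

\begin{thm}\label{thm:furstenberg}
For all $n\geq2$, $\alpha\in(0,1]$, $\beta\in(0,n-1]$, and $E\in F^n_{\alpha\beta}$,
\[\dim_H(E)\geq\Big(\frac12+\kappa(\alpha)\Big)\beta-3\,.\]
\end{thm}

\begin{proof}
Let $B$ attain the minimum in Theorem~\ref{thm:pts} for $E$, and let $0<\ve<\min\{\alpha,\beta\}$. That theorem, applied to $J$, gives $e\in J$ with $\dim^B(e)>\beta-\ve$. After permuting coordinates, we may write $\ell_e=\{(x,ax+b):x\in\R\}$ with $a,b\in\R^{n-1}$. Near $e$, the passage between directions and slopes is computable and bi-Lipschitz, so $\dim^B(a)=\dim^B(e)$.

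The set $\{x:(x,ax+b)\in E\}$ has Hausdorff dimension at least $\alpha$. By Theorem~\ref{thm:pts}, it contains a point $x$ with $\dim^{B,a,b}(x)>\alpha-\ve$. Theorem~\ref{thm:main} now gives
\[\dim_H(E)\geq\dim^B(x,ax+b)\geq\Big(\frac12+\kappa(\alpha-\ve)\Big)(\beta-\ve)-3\,.\]
Let $\ve\to0$.
\end{proof}

The following example, a simplified form of the usual lattice construction, shows that the dependence on $\alpha$ is correct up to a constant and the logarithmic factor.

\begin{obs}
For $0<\alpha<1/2$ and $n\geq2$, some $E\in F^n_{\alpha,n-1}$ has
\[\dim_H(E)\leq\Big(\frac12+\alpha\Big)(n-1)+\alpha\,.\]
\end{obs}

\begin{proof}
Let $d=n-1$, and fix integers $r_j$ with $r_{j+1}/r_j\to\infty$. Let $C_\theta$ be the set of points in $[0,1]$ whose binary digits vanish at all positions in $\bigcup_j(\theta r_j,r_j]$. Then $\dim_H(C_\theta)=\theta$. Put
\[E_0=\{(x,P+xQ):x\in C_\alpha,\ P,Q\in C_{1/2}^d\}\,.\]
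Counting grid points at the precisions $r_j$ gives $\dim_H(E_0)\leq\alpha+(\frac12+\alpha)d$.

By Marstrand's projection theorem, some $y>2$ has $\dim_H(C_{1/2}+yC_{1/2})=1$. The map $(x,z)\mapsto(1,z)/(y-x)$ is bi-Lipschitz on $E_0$, and it sends the line $z=P+xQ$ to a line of slope $P+yQ$. These slopes form a set of dimension $d$. Take $E$ to be the image of $E_0$.
\end{proof}

\subsection{Exceptional Slices}

For $F\subseteq\R^d\times\R^d$, let $\pi_xF=\{ax+b:(a,b)\in F\}$ be the slice at $x$ of the corresponding family of lines. Taking Cartesian powers of $F$ removes the additive constant from Lemma~\ref{lem:lines}, so the next bound exceeds $\beta/2$ in every dimension. For $d=1$ it is weaker than the sharp result of~\cite{RenWan23}.

\begin{thm}\label{thm:exceptional}
Let $F\subseteq\R^d\times\R^d$ be compact, and let $\beta=\dim_H\{a:(a,b)\in F\}$. For every $\alpha\in(0,1)$,
\[\dim_H\Big\{x\in\R:\dim_H(\pi_xF)<\Big(\frac12+\kappa(\alpha)\Big)\beta\Big\}\leq\alpha\,.\]
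\end{thm}

\begin{proof}
Suppose not. By countable stability, there are $R>0$ and positive rationals $\alpha'>\alpha$, $\beta'<\beta$, and $u<(\frac12+\kappa(\alpha'))\beta'$ such that
\[X=\{x\in[-R,R]:\dim_H(\pi_xF)<u\}\]
has Hausdorff dimension greater than $\alpha'$. We may take $R$ to be an integer with $F\subseteq[-R,R]^{2d}$. By Frostman's lemma and the lifting of measures under continuous maps, $F$ carries a probability measure $\nu$ whose first marginal gives each dyadic cube of side $2^{-t}$ mass at most a constant times $2^{-\beta't}$.

Let $W_r$ be the set of $x'\in\delta\Z\cap[-R,R]$ for which there is a Borel set $F_{x'}\subseteq F$ with
\[\nu(F_{x'})\geq r^{-2}\qquad\text{and}\qquad\cN(\pi_{x'}F_{x'})\leq r2^{ur}\,.\]
If $x\in X$, then $\pi_xF$ has arbitrarily fine covers by balls of dyadic radii that use at most $2^{ur}$ balls of radius $2^{-r}$ for each $r$. In each such cover, the balls of some one radius $2^{-r}$ account for $\nu$-mass at least $r^{-2}$. Hence $x\uhr r\in W_r$ for infinitely many $r$.

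Let $B$ encode all the sets $W_r$. By Theorem~\ref{thm:pts}, some $x\in X$ has $\dim^B(x)>\alpha'$. By Lemma~\ref{lem:spread}(i), $W_r$ contains an $(r,\alpha')$-set $Y$ for infinitely many $r$.

Fix $j\geq1$, and regard the elements of $F^j$ as lines with slopes in $\R^{jd}$. For each $x'\in Y$ we have $\nu^j(F_{x'}^j)\geq r^{-2j}$. So a set of lines of $\nu^j$-measure at least $r^{-2j}/2$ has the property that each of them lies in $F_{x'}^j$ for at least a fraction $r^{-2j}/2$ of the points $x'\in Y$. For each such line, these points $x'$ form an $(r,\alpha')$-set. By Lemma~\ref{lem:spread}(ii), the rounded slopes of these lines contain an $(r,j\beta')$-set.

Rounding the slopes moves the relevant points by $\lesssim\delta$. So Lemma~\ref{lem:lines} applies with $D=1+ju$, and
\[1+ju\geq\Big(\frac12+\kappa(\alpha')\Big)j\beta'-3\,.\]
For large $j$ this contradicts the choice of $u$.
\end{proof}

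\section{Conclusion}

Theorem~\ref{thm:furstenberg} shows that any positive dimension along the lines forces a Furstenberg set to exceed dimension $n/2$ by a fixed multiple of $n$ when $n$ is large, and it determines that multiple up to a factor $O(\log^3(2/\alpha))$. The logarithms come only from Lemma~\ref{lem:formula}. Formulas of size $O(1/\alpha)$ there would give a gain proportional to $\alpha$. The conjectured constant $1/2$ seems to require a different method, since the Balog--Szemer\'edi--Gowers theorem already loses a constant factor. It also remains open to remove the additive constant from Theorem~\ref{thm:main}.

\begin{thebibliography}{99}
\bibitem{BLMN05} Y. Bartal, N. Linial, M. Mendel, and A. Naor. On metric Ramsey-type phenomena. \emph{Ann. of Math.} 162 (2005).
\bibitem{Bour99} J. Bourgain. On the dimension of Kakeya sets and related maximal inequalities. \emph{Geom. Funct. Anal.} 9 (1999).
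\bibitem{Bour10} J. Bourgain. The discretized sum-product and projection theorems. \emph{J. Anal. Math.} 112 (2010).
\bibitem{BKT04} J. Bourgain, N. Katz, and T. Tao. A sum-product estimate in finite fields, and applications. \emph{Geom. Funct. Anal.} 14 (2004).
\bibitem{Bukh08} B. Bukh. Sums of dilates. \emph{Combin. Probab. Comput.} 17 (2008).
\bibitem{CSWZ26} A. Cohen, P. Shmerkin, H. Wang, and D. Zakharov. Spread-out Furstenberg sets II: general configurations and fractal restricted projections. arXiv:2610.13682.
\bibitem{CsoStu26} M. Cs\"ornyei and D. M. Stull. Hyperplane incidences and distance sets in higher dimensions. arXiv:2609.38742.
\bibitem{Hera19} K. H\'era. Hausdorff dimension of Furstenberg-type sets associated to families of affine subspaces. \emph{Ann. Acad. Sci. Fenn. Math.} 44 (2019).
\bibitem{KatTao99} N. Katz and T. Tao. Bounds on arithmetic projections, and applications to the Kakeya conjecture. \emph{Math. Res. Lett.} 6 (1999).
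\bibitem{LutLut18} J. H. Lutz and N. Lutz. Algorithmic information, plane Kakeya sets, and conditional dimension. \emph{ACM Trans. Comput. Theory} 10 (2018).
\bibitem{LutStu20} N. Lutz and D. M. Stull. Bounding the dimension of points on a line. \emph{Inform. and Comput.} 275 (2020).
\bibitem{Mann42} H. B. Mann. A proof of the fundamental theorem on the density of sums of sets of positive integers. \emph{Ann. of Math.} 43 (1942).
\bibitem{Matt95} P. Mattila. \emph{Geometry of Sets and Measures in Euclidean Spaces}. Cambridge University Press, 1995.
\bibitem{MolRel12} U. Molter and E. Rela. Furstenberg sets for a fractal set of directions. \emph{Proc. Amer. Math. Soc.} 140 (2012).
\bibitem{OrpShm23} T. Orponen and P. Shmerkin. Projections, Furstenberg sets, and the $ABC$ sum-product problem. arXiv:2301.10199.
\bibitem{OrpShm26} T. Orponen and P. Shmerkin. Spread-out Furstenberg sets I: the sticky case. arXiv:2610.13677.
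\bibitem{RenWan23} K. Ren and H. Wang. Furstenberg sets estimate in the plane. arXiv:2308.08819.
\bibitem{Stul22} D. M. Stull. The dimension spectrum conjecture for planar lines. arXiv:2102.00134.
\bibitem{Tao25} T. Tao. Sum-difference exponents for boundedly many slopes, and rational complexity. Preprint, 2025.
\bibitem{TaoVu06} T. Tao and V. Vu. \emph{Additive Combinatorics}. Cambridge University Press, 2006.
\bibitem{Wang26} X. Wang. OpenAI's proof of the local smoothing conjecture: a harmonic analytic perspective. arXiv:2611.30274.
\bibitem{Zhan17} R. Zhang. Polynomials with dense zero sets and discrete models of the Kakeya conjecture and the Furstenberg set problem. \emph{Selecta Math.} 23 (2017).
\end{thebibliography}

\appendix
\section{Technical Appendix}

\subsection{Extracting $(r,s)$-sets}\label{ssec:spread}

\begin{proof}[Proof of Lemma~\ref{lem:spread}]
Let $n_t=\lceil2^{s(r-t)}\rceil$. Go through $W_r$ in order, using the order of enumeration in case (i). Keep a point unless this would put more than $n_t$ kept points in a dyadic cube of side $2^{-t}$, for some $0\leq t\leq r$. Let $W$ be the set of kept points. We must show that $\#W\gtrsim2^{sr}$.

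Call a cube of side $2^{-t}$ \emph{full} if it contains $n_t$ points of $W$. There are at most $2^{-s(r-t)}\#W$ full cubes of that side. Every point of $W_r$ lies in a full cube. For rejected points this holds by construction, and for kept points it holds because $n_r=1$.

In case (i), let $z$ lie in a full cube of side $2^{-t}$. Given $r$, $t$, and $B$, the full cubes of that side can be enumerated. Describing the cube by its place in this enumeration gives
\[K^B_t(z)\leq\log\#W-s(r-t)+O(\log r)\,.\]
Since $\dim^B(z)>s$, the left side is at least $st$ minus a constant. So $\log\#W\geq sr-O(\log r)$.

In case (ii), summing the masses of the full cubes gives
\[1\lesssim\sum_{t=0}^r2^{-s(r-t)}\,\#W\cdot2^{-st}=(r+1)\,2^{-sr}\,\#W\,.\qedhere\]
\end{proof}

\subsection{A Subtree with Common Branching Levels}\label{ssec:tree}

\begin{proof}[Proof of Lemma~\ref{lem:tree}]
By~(\ref{eq:S}), some unit interval contains $\gtrsim2^{\alpha t}$ points of $S$ that are $2^{-t}$-separated. As $t\geq\sqrt r$, there are at least $2^{2\alpha t/3}$ of them. Theorem~\ref{thm:blmn} gives a subset $S'$ of at least $2^{\alpha t/3}$ of these points, with an ultrametric $\varrho$.

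The \emph{nodes of level $j$} are the classes of the equivalence relation $\varrho\leq\Delta2^{-j}$ on $S'$. They form a tree whose root, at level $0$, is $S'$. At level $t'=t+\lceil\log\Delta\rceil+1\leq2t$ all nodes are singletons. If $\xi$ and $\xi'$ lie in different children of a node of level $j$, then
\[2^{-j-1}<|\xi-\xi'|\leq\Delta2^{-j}\,.\]
In particular, each node has at most $3\Delta$ children.

We assign to each node $v$ of level $j$ a family $\mathcal F(v)$ of sets of integers in $[j,t')$. At level $t'$, let $\mathcal F(v)=\{\emptyset\}$. For $j<t'$, put $T'$ in $\mathcal F(v)$ if it belongs to the family of some child of $v$. Also put $\{j\}\cup T'$ in $\mathcal F(v)$ if $T'$ belongs to the families of at least two children. By induction from the leaves, every $T\in\mathcal F(v)$ admits a map $\phi:\{0,1\}^T\to v$ with the separation property in the lemma.

A second induction gives
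\[\#v\leq\sum_{T\in\mathcal F(v)}(3\Delta)^{\#T}\,.\]
Indeed, add up this inequality over the children of $v$. A set $T'$ that occurs for only one child is paid for by the term $T'$. A set that occurs for several children, at most $3\Delta$ of them, is paid for by the term $\{j\}\cup T'$.

Let $\gamma=c_1\alpha/m$, and suppose that every member of $\mathcal F(S')$ has at most $\gamma t'$ elements. Then
\[2^{\alpha t/3}\leq\sum_{i\leq\gamma t'}\binom{t'}{i}(3\Delta)^i\leq\Big(\frac{3e\Delta}{\gamma}\Big)^{2\gamma t}\,.\]
Since $\log(m/\alpha)\leq2m$, the logarithm of the right side is at most $2c_1\alpha t\,(2+\log(3e\Delta/c_1))$. This is less than $\alpha t/3$ if $c_1$ is a small enough absolute constant, a contradiction. So some member of $\mathcal F(S')$ has more than $\gamma t$ elements. Pass to a subset of size $\lceil\gamma t\rceil$, and set the remaining bits equal to $0$.
\end{proof}

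\subsection{Retaining a Dense Set of Pairs}\label{ssec:bsg}

We use two results from~\cite{TaoVu06}. The Balog--Szemer\'edi--Gowers theorem states that if $G\subseteq P\times Q$ has at least $V^2/H$ elements, and $P$, $Q$, and $\{p+q:(p,q)\in G\}$ each have at most $V$ elements, then there are $P'\subseteq P$ and $Q'\subseteq Q$ with at least $H^{-O(1)}V$ elements each and $\#(P'+Q')\leq H^{O(1)}V$. The Pl\"unnecke--Ruzsa inequality states that if $\#(P'+Q')\leq L\,\#Q'$, then $\#(P'+P'+P'-P'-P'-P')\leq L^6\#Q'$.

\begin{proof}[Proof of Lemma~\ref{lem:bsg}]
Discard each pair whose first coordinate occurs in fewer than $V/(2H)$ pairs. At least $V^2/(2H)$ pairs remain. Apply the Balog--Szemer\'edi--Gowers theorem to them, and let $A=P'-P'$. The two bounds on $A$ follow from the Pl\"unnecke--Ruzsa inequality.

Let $G_1$ be the set of pairs in $G$ with first coordinate in $P'$. Then $\#G_1\geq\#P'\cdot V/(2H)\geq H^{-O(1)}V^2$. By the Cauchy--Schwarz inequality, there are at least $(\#G_1)^2/V$ triples $(p,p',q)$ with $(p,q),(p',q)\in G_1$. The sum $p'+q$ takes at most $V$ values, so it takes some value $s$ on at least $(\#G_1)^2/V^2\geq H^{-O(1)}V^2$ of these triples.

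Each such triple is determined by its pair $(p,q)$, which lies in $P'\times(s-P')$. For any $p_0\in P'$ and $q_0=s-p_0$, this product is contained in $(p_0+A)\times(q_0+A)$.
\end{proof}

\end{document}
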